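\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mO}{\mathcal{O}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\tr}{tr}

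\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lower bounds for congruence modules]{Lower bounds for congruence modules of Hilbert modular forms and the connectedness of the Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field of degree $d$. We prove that the congruence module of every Hilbert newform over $F$ of fixed level, trivial character and even parallel weight $k$ has order at least $(ck)^{dkr/2}$, where $r$ is the degree of its coefficient field and $c>0$ is a constant. In level one we bound from below the congruence module between any set of eigenforms and its complement. It follows that for all large $k$ any two eigenforms are joined by a chain of congruences, in analogy with a theorem of Mazur in weight two. We also determine the successive minima and the root discriminant of the Hecke algebra up to factors $e^{O(k)}$, and deduce that the exponent in the first bound is within a factor $2$ of the best possible.
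\end{abstract}

\maketitle

\section{Introduction}

The congruences between a Hecke eigenform $f$ and the other eigenforms of the same weight and level are measured by a finite module, the congruence module of $f$. By the work of Hida \cite{Hida}, extended to Hilbert modular forms by Dimitrov \cite{Dimitrov}, this module is governed by an adjoint $L$-value divided by a product of periods. That description does not tell us how large the module is, because the periods are defined by means of an integral structure and are as hard to estimate as the module itself. Two basic problems therefore remain. How many congruences must an eigenform have? And can the eigenforms be divided into two sets with no congruence between them?

In weight two one can use the geometry of Jacobians. For an optimal elliptic curve of conductor $N$ the modular degree divides the congruence number \cite{Zagier}, and Watkins \cite{Watkins} gave an explicit form of the lower bound $N^{7/6-\epsilon}$ for it. Polynomial upper bounds are tied to the $abc$ conjecture \cite{Murty}. Ullmo \cite{Ullmo} estimated the discriminant of the Hecke algebra by means of the Faltings height of $J_0(N)$. Mazur \cite[Chapter II, Section 10]{Mazur} deduced from the irreducibility of the theta divisor that the Hecke algebra of prime level has connected spectrum, and Dieulefait and Pacetti \cite{DP} used the connectedness of certain Hecke algebras to construct chains of congruences between Hilbert modular forms.

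Less is known when the weight grows. Jochnowitz \cite{Jochnowitz} studied the growth of the local components of the Hecke algebra modulo a fixed prime. The work closest to ours is that of Chinburg, Guignard and Soul\'e \cite{CGS}, who studied the Petersson norms of integral cusp forms for $\SL_2(\bfZ)$ and related the presence of forms of small norm to congruences between eigenforms. In this paper we answer both questions in large weight, over an arbitrary totally real field: the first for newforms of any fixed level, and the second in level one.

To state the results, let $F$ be a totally real field of degree $d$ and fix a level $\fn$. We consider cusp forms of even parallel weight $k$ and trivial central character. Let $f$ be a newform, $K_f$ its coefficient field and $\eta_f\subset\mO_{K_f}$ its congruence ideal. We prove (Theorem \ref{thm:newform}) that
\begin{equation}\label{eq:intro1}
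\#(\mO_{K_f}/\eta_f)\ \geq\ (ck^d)^{k[K_f:\bfQ]/2},
\end{equation}
where $c>0$ depends only on $F$ and $\fn$. There is no hypothesis on $f$, on $K_f$, or on the associated Galois representations. As far as we know, \eqref{eq:intro1} is new even for $\SL_2(\bfZ)$.

Now let the level be one, let $\bfT_k$ be the Hecke algebra over $\bfZ$, and let $D$ be its rank. If $\Sigma$ is any set of $s$ normalized eigenforms, $0<s<D$, then the congruence ideal $\eta_\Sigma\subset\mO_K$ between $\Sigma$ and its complement satisfies
\begin{equation}\label{eq:intro2}
\#(\mO_K/\eta_\Sigma)\ \geq\ \left(\frac{ck^d}{\min\{s,k^{d/2}\}}\right)^{k[K:\bfQ]/2}
\end{equation}
(Theorem \ref{thm:sets}). In particular the spectrum of $\bfT_k$ is connected for all large $k$. We also show (Theorem \ref{thm:minima}) that
\begin{equation}\label{eq:intro3}
\log\disc\bfT_k=kD\log D+O(kD).
\end{equation}
This implies that the exponent $k/2$ in \eqref{eq:intro1} cannot be replaced by $(1+\epsilon)k$; see Remark \ref{rem:sharp}. For $F=\bfQ$, formula \eqref{eq:intro3} can also be extracted from the arithmetic Hilbert--Samuel theorem of Berman and Freixas i Montplet \cite{BF}.

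All three results come from one statement (Theorem \ref{thm:main}). In level one it says that an element of $\bfT_k\otimes\overline{\bfQ}$ of height at most $X^{k/2}$ is a linear combination of the operators $T(\fa)$ with $\Nm\fa\ll X$. The operators with $\Nm\fa$ less than a small multiple of $k^d$ are linearly independent. So in this range the Hecke algebra behaves like a polynomial ring, and a polynomial ring has no zero divisors.

The link with congruences is the familiar fact that, for an integral form $g$, the denominator of $\langle g,f\rangle/\langle f,f\rangle$ divides $\eta_f$; see for example \cite{Zagier}, or \cite[Section 4]{BK} for unitary groups. Usually $g$ is chosen so that this ratio is an $L$-value whose denominator can be examined. We take instead integral forms $g$ which vanish to high order at the cusps. Every conjugate of the ratio is then very small, so the ratio is either zero or has a very large denominator.

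Our method has limits. It bounds the order of a congruence module but says nothing about the size of the individual primes dividing it. It also gives connectedness only beyond a weight depending on $F$, which we have not made explicit.

\section{Notation and terminology}

\subsection{Number fields}
Let $F$ be a totally real field of degree $d$ with ring of integers $\mO$, different $\fd$ and adele ring $\bfA$. We embed $F$ in $\bfR^d$, and write $\tr$ and $\Nm$ for the sum and the product of the coordinates. The norm of an ideal is also denoted by $\Nm$. For $L\subset F$ we let $L^+$ be the set of totally positive elements of $L$. We put $e(z)=e^{2\pi iz}$, and $\bfH$ is the upper half-plane. We will use the fact that for $X\geq1$ the number of non-zero ideals of $\mO$ of norm at most $X$ lies between two positive multiples of $X$.

We fix a non-zero ideal $\fn\subset\mO$. The weight $k$ is always even. \emph{All constants, explicit or implied, are positive and depend only on $F$ and $\fn$.}

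\subsection{Automorphic forms}
We use the conventions of Shimura \cite[Sections 1 and 2]{Shimura}. Let $\mK$ be the group of finite adelic matrices with unit determinant, diagonal entries in $\widehat{\mO}$, upper right entry in $\fd^{-1}\widehat{\mO}$ and lower left entry in $\fn\fd\widehat{\mO}$. Set
\[
Y=\GL_2(F)\backslash\GL_2(\bfA)/\bfA^\times\mK\SO(2)^d .
\]
Let $M_k$ be the space of holomorphic Hilbert modular forms of parallel weight $k$, level $\mK$ and trivial central character, viewed as functions on $\GL_2(\bfA)$, and let $S_k$ be the subspace of cusp forms. Then $M=\bigoplus_{k\geq0}M_k$ is a graded ring and $S=\bigoplus_k S_k$ is an ideal in it. We write $(S^j)_k$ for the weight $k$ part of the $j$th power of this ideal. For $g\in M_k$ the absolute value $|g|$ is a function on $Y$. For $g\in S_k$ its $L^2$-norm is the Petersson norm $\|g\|$.

Each cusp $x$ of $Y$ has a coordinate $z=u+iy\in\bfH^d$ in which its stabilizer $\Gamma_x$ acts by maps $z\mapsto\varepsilon z+b$. The multipliers $\varepsilon$ form a subgroup $U_x$ of finite index in the totally positive units. A form $g\in M_k$ has a $\Gamma_x$-invariant expansion
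\[
g_x(z)=a_x(0,g)+\sum_{\xi\in L_x^+}a_x(\xi,g)\,e(\tr\xi z),
\]
where $L_x$ is a fractional ideal. We fix $n_x>0$ with $\Nm\xi\geq n_x$ for all $\xi\in L_x^+$, and we normalize the expansion so that $g\mapsto g_x$ is a ring homomorphism and
\[
|g|=(n_x\Nm y)^{k/2}\,|g_x(z)| .
\]
Let $\Xi$ be the set of pairs $\iota=(x,\xi)$, where $x$ is a cusp and $\xi$ runs over representatives for $L_x^+/U_x$. We put $a_\iota(g)=a_x(\xi,g)$ and $\Nm(\iota)=\Nm\xi/n_x\geq1$. Replacing $\xi$ by another representative multiplies $a_\iota$ by a root of unity.

Let $\ft$ run over representatives of the narrow ideal classes, with $\mO$ among them. To each $\ft$ there corresponds a \emph{standard} cusp $x$. For it $L_x=\ft$, the group $U_x$ consists of all totally positive units, and we take $n_x=\Nm\ft$. The coefficient $a_x(\xi,g)$ then depends only on the ideal $\fa=\xi\ft^{-1}$, and is the usual Fourier coefficient $c(\fa,g)$. If $\fn=\mO$, every cusp is standard, and $\Xi$ is identified with the set of non-zero ideals of $\mO$ in a way that preserves norms.

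We call $g$ \emph{integral} if its expansions at the standard cusps have coefficients in $\bfZ$. A product of integral forms is integral. We will use the following standard facts.

\begin{itemize}
\item[(A)] The $\bfC$-algebra $M$ is finitely generated \cite{BB}. The spaces $M_k$ and $S_k$ are spanned by integral forms \cite{Shimura,Rapoport}. The space $M_0$ is spanned by the characteristic functions of the components of $Y$.
\item[(B)] The variety $\Proj M$ is obtained from $Y$ by adding the cusps. The sheaf attached to the shifted module $M(k)$ is the sheaf of forms of weight $k$, and it is invertible near every cusp $x$. Fourier expansion identifies its completed stalk at $x$, compatibly with products, with the local ring $R_x$ of $\Gamma_x$-invariant formal series $a(0)+\sum_{\xi\in L_x^+}a(\xi)e(\tr\xi z)$. See \cite{BB}, \cite[Chapter II]{Freitag} and \cite{Chai}.
\item[(C)] For $b$ large, $Y$ is covered by the images of the Siegel sets
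\[
\fS_x=\{z\in\bfH^d:\ |u_i|\leq b,\ \ y_i\geq 1/b,\ \ y_i\leq by_j\ \text{ for all } i,j\},
\]
one at each cusp, and the fibers of $\fS_x\to Y$ have bounded cardinality. On $\fS_x$ the function $g_x$ is bounded, and if $g$ is a cusp form it decays exponentially in $y_1$. See \cite[Chapter I]{Freitag}.
\end{itemize}

\subsection{Hecke algebras and congruence ideals}
Let $\bfT_k$ be the subring of $\operatorname{End}(S_k)$ generated by the Hecke operators $T(\fa)$, for all non-zero ideals $\fa\subset\mO$. It is commutative, is free of finite rank over $\bfZ$, and preserves integral forms. One has $c(\mO,T(\fa)g)=c(\fa,g)$ \cite[Section 2]{Shimura}. For $t\in\bfT_k\otimes\bfC$ define a linear form on $S_k$ by
\[
\beta_t(g)=c(\mO,tg).
\]
Since $c(\fa,tg)=\beta_t(T(\fa)g)$, the linear form $\beta_t$ determines $t$.

\begin{lemma}\label{lem:hecke}
There is a prime ideal $\fp=(\varpi)$, with $\varpi$ totally positive, such that for all $k$, all cusps $x$ and all $g\in S_k$,
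\[
a_x(\xi,T(\fp)g)=a_x(\varpi\xi,g)+\Nm\fp^{\,k-1}a_x(\xi/\varpi,g).
\]
The last term is zero if $\xi/\varpi\notin L_x$.
\end{lemma}

\begin{proof}
Represent the cusps by finitely many finite adelic matrices $h_x$. Choose $\fp\nmid\fn\fd$ such that every $h_x$ has its $\fp$-component in $\GL_2(\mO_\fp)$, and such that $\fp$ has a totally positive generator $\varpi\equiv1$ modulo a sufficiently divisible ideal $\fb$ prime to $\fp$. Choose representatives $b\in\fb$ for $\mO/\fp$. The coset representatives
$\left[\begin{smallmatrix}\varpi&b\\0&1\end{smallmatrix}\right]$ and
$\left[\begin{smallmatrix}1&0\\0&\varpi\end{smallmatrix}\right]$
of $T(\fp)$ then lie in $h_x\mK h_x^{-1}$ at all finite places other than $\fp$. Left invariance under $\GL_2(F)$ gives
\[
(T(\fp)g)_x(z)=\Nm\fp^{-1}\sum_b g_x\!\left(\frac{z-b}{\varpi}\right)+\Nm\fp^{\,k-1}g_x(\varpi z),
\]
and we compare coefficients.
\end{proof}

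\begin{definition}
Let $K\subset\bfC$ be a number field and $t\in\bfT_k\otimes K$. The \emph{denominator} of $t$ is the ideal
\[
\eta(t)=\{\alpha\in\mO_K:\ \alpha t\in\bfT_k\otimes\mO_K\},
\]
and the \emph{height} of $t$ is
\[
H(t)=\Big(\Nm\eta(t)\prod_{\sigma:K\to\bfC}\|\sigma t\|\Big)^{1/[K:\bfQ]},
\]
where $\|\sigma t\|$ is the operator norm on $S_k$. The height does not change when $K$ is enlarged.
\end{definition}

Let $f\in S_k$ be a newform, normalized by $c(\mO,f)=1$, with coefficient field $K_f$. By strong multiplicity one the orthogonal projection $e_f$ onto $\bfC f$ lies in $\bfT_k\otimes K_f$, and $\sigma e_f=e_{\sigma f}$. We set $\eta_f=\eta(e_f)$, so that
\[
H(e_f)^{[K_f:\bfQ]}=\#(\mO_{K_f}/\eta_f).
\]
If $\lambda_f:\bfT_k\otimes\mO_{K_f}\to\mO_{K_f}$ gives the eigenvalues of $f$, then $\eta_f=\lambda_f(\Ann(\ker\lambda_f))$. Thus $\eta_f$ is the usual congruence ideal and $\mO_{K_f}/\eta_f$ is the congruence module.

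Suppose that $\fn=\mO$. Then the $T(\fa)$ are self-adjoint, and the normalized eigenforms are an orthogonal basis of $S_k$. For a set $\Sigma$ of normalized eigenforms put $e_\Sigma=\sum_{f\in\Sigma}e_f$. If $e_\Sigma\in\bfT_k\otimes K$, we put $\eta_\Sigma=\eta(e_\Sigma)$. All conjugates of $e_\Sigma$ are orthogonal projections, so $H(e_\Sigma)^{[K:\bfQ]}=\#(\mO_K/\eta_\Sigma)$ when $\Sigma$ is non-empty.

\section{Cusp forms of small norm}

In this section we show that a cusp form which vanishes to high order at the cusps is a linear combination of integral forms of small norm. All the estimates have to be linear in the order of vanishing.

\subsection{Expansions at the cusps}
Let $\fm_x$ be the maximal ideal of $R_x$. The first lemma is an instance of the linear growth of the regularity of powers of an ideal \cite{CHT}. We include the short proof.

\begin{lemma}\label{lem:jets}
There is a constant $C_0$ such that for $j\geq1$ and $k\geq C_0j$, Fourier expansion induces an isomorphism
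\[
M_k/(S^j)_k\ \xrightarrow{\ \sim\ }\ \bigoplus_xR_x/\fm_x^j .
\]
\end{lemma}

\begin{proof}
Choose $E\in M_w$, $w>0$, which vanishes at no cusp. The constant terms embed $M/S$ in a product of polynomial rings in one variable, one for each cusp, and this product is a finite $\bfC[E]$-module. Hence $M/(S,E)$ has finite dimension.

The ring $G=\bigoplus_{i\geq0}S^i/S^{i+1}$ is bigraded by $i$ and the weight. It is generated over $M/S$ by finitely many elements with $i=1$, so it is noetherian. In $G/EG$ the part of degree $i$ is therefore concentrated in weights $O(i+1)$. The same holds for the kernel of multiplication by $E$ on $G$, because this kernel is a finitely generated $G/EG$-module. So, for a suitable $C_0$, multiplication by $E$ is a bijection $G_{i,k}\to G_{i,k+w}$ whenever $k\geq C_0(i+1)$.

It follows that for $k\geq C_0j$ the natural map from $(M/S^j)_k$ to the weight $k$ part of $(M/S^j)[1/E]$ is bijective. The ideal $S$ defines the set of cusps with its reduced structure, and this set lies in the affine open subset of $\Proj M$ where $E\neq0$. By (B), the weight $k$ part of $(M/S^j)[1/E]$ is $\bigoplus_xR_x/\fm_x^j$.
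\end{proof}

For $\xi\in L_x^+$ put $|\xi|=(\Nm\xi/n_x)^{1/d}$. For $r>0$ let $\Fil^rR_x$ consist of the series in $\fm_x$ with $a(\xi)=0$ whenever $|\xi|<r$. The next lemma is in the spirit of Izumi's theorem \cite{Izumi}; here it can be proved directly.

\begin{lemma}\label{lem:fil}
There is a constant $C_1$ such that for all $j\geq1$ and all cusps $x$,
\[
\Fil^{C_1j}R_x\subset\fm_x^j\subset\Fil^jR_x .
\]
\end{lemma}

\begin{proof}
The second inclusion follows from $|\xi|\geq1$ and Minkowski's inequality $|\xi+\xi'|\geq|\xi|+|\xi'|$. The first is clear if $d=1$, since $R_x$ is then a ring of power series in one variable. Assume $d\geq2$.

For $\xi\in L_x^+$ let $\varphi_\xi\in\fm_x$ be the sum of $e(\tr(\xi\,\gamma z))$ over $\gamma\in\Gamma_x$ modulo translations. Every element of $\fm_x$ is an infinite linear combination of the $\varphi_\xi$ with $\xi\in L_x^+/U_x$. Only finitely many orbits have $|\xi|$ below a given bound. We have
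\begin{equation}\label{eq:product}
\varphi_\mu\varphi_\nu=\varphi_{\mu+\nu}+\sum_{1\neq\varepsilon\in U_x}\zeta_\varepsilon\,\varphi_{\mu+\varepsilon\nu}
\end{equation}
for certain roots of unity $\zeta_\varepsilon$.

We first show that $\varphi_{\mu+\nu}$ is the leading term when $\mu$ and $\nu$ are nearly proportional. Let $s_l$ be the $l$th elementary symmetric function on $\bfR^d$. For $0<l<d$ and $1\neq\varepsilon\in U_x$, the inequality between arithmetic and geometric means gives $s_l(\varepsilon)>\binom dl$. Also $s_l(\varepsilon)\to\infty$ as $\varepsilon$ leaves finite subsets of $U_x$. So there is $\theta>1$ with $s_l(\varepsilon)>\theta^d\binom dl$ for all such $l$ and $\varepsilon$. If $\rho\in\bfR_{>0}^d$ satisfies $\max\rho_i\leq\theta\min\rho_i$, then
\[
s_l(\varepsilon\rho)\geq(\min\rho_i)^ls_l(\varepsilon)>(\max\rho_i)^l\tbinom dl\geq s_l(\rho)\qquad(0<l<d),
\]
while $s_d(\varepsilon\rho)=s_d(\rho)$. Summing over $l$ gives $\Nm(1+\varepsilon\rho)>\Nm(1+\rho)$. If $\rho=\nu/\mu$ satisfies this condition, we obtain
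\begin{equation}\label{eq:leading}
|\mu+\varepsilon\nu|>|\mu+\nu|\qquad(1\neq\varepsilon\in U_x).
\end{equation}

By the unit theorem, every orbit has a representative $\xi$ with $\xi/|\xi|$ in a fixed compact subset of $\bfR^d_{>0}$. Let $Q$ be a large constant and suppose $|\xi|\geq4Q$. Put $q=Q/|\xi|\leq1/4$, and let $\nu$ be a point of $L_x$ nearest to $q\xi$. Then $\nu$ belongs to a finite set depending only on $Q$, and
\[
\nu_i=q\xi_i(1+\delta_i),\qquad\delta_i=O(1/Q).
\]
For $Q$ large, $\nu$ and $\mu=\xi-\nu$ lie in $L_x^+$, and $|\mu|\geq(1-2q)|\xi|=|\xi|-2Q$. Moreover the numbers
\[
\frac{\nu_i}{\mu_i}=\frac{q(1+\delta_i)}{1-q(1+\delta_i)}
\]
are within a factor $\theta$ of one another. By \eqref{eq:product} and \eqref{eq:leading}, the series $\varphi_\xi-\varphi_\mu\varphi_\nu$ involves only exponents $\xi'$ with $|\xi'|>|\xi|$.

Let $r\geq4Q$. Removing leading terms successively, we can write any element of $\Fil^rR_x$ as a finite sum $\sum_\nu\varphi_\nu b_\nu$ with $b_\nu\in\Fil^{r-2Q}R_x$. Thus $\Fil^rR_x\subset\fm_x\Fil^{r-2Q}R_x$. Applying this $j$ times shows that $C_1=4Q$ has the required property.
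\end{proof}

\subsection{Petersson norms}

\begin{lemma}\label{lem:small}
There is a constant $C_2$ such that for all $j\geq1$ and $k\geq2$, the space $(S^j)_k$ is spanned by integral forms $g$ with
\[
\|g\|\leq(C_2k/j)^{dk/2}.
\]
\end{lemma}

\begin{proof}
By (A) we may fix finitely many integral forms of positive weight which generate $M$ over $M_0$, and finitely many which generate the ideal $S$. Then $(S^j)_k$ is spanned by products $g$ of the characteristic function of a component of $Y$ and at most $k/2$ of these forms, of which at least $j$ are cusp forms. By (C) there are constants $C,C',\kappa$ such that on each $\fS_x$
\[
|g|\leq C^k\,y_1^{dk/2}e^{-\kappa jy_1}\leq(C'k/j)^{dk/2}.
\]
Since $Y$ has finite volume, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:first}
There is a constant $C_3$ such that for all $k\geq 2$ and $g\in S_k$,
\[
|c(\mO,g)|\leq(C_3/k)^{dk/2}\|g\|.
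\]
\end{lemma}

\begin{proof}
Let $x$ be the standard cusp with $L_x=\mO$. Consider the region in which $u$ runs over a fundamental parallelotope for $\fd^{-1}$ and $y\in[k,k+1]^d$. It lies in a Siegel set independent of $k$, so it maps to $Y$ with bounded multiplicity. Bessel's inequality in the variable $u$ gives
\begin{align*}
\|g\|^2&\gg|c(\mO,g)|^2\int_{[k,k+1]^d}(\Nm y)^{k-2}e^{-4\pi\tr y}\,dy\\
&\geq|c(\mO,g)|^2\,k^{d(k-2)}e^{-4\pi d(k+1)}.\qedhere
\end{align*}
\end{proof}

For $X>0$ put
\[
V_X=\{g\in S_k:\ a_\iota(g)=0\text{ for all $\iota\in\Xi$ with }\Nm(\iota)\leq X\}.
\]

\begin{prop}\label{prop:key}
There are constants $a$, $B$ and $C_4$ such that the following hold for all $k\geq2$.
\begin{itemize}
\item[(i)] The linear forms $a_\iota$ with $\Nm(\iota)\leq ak^d$ are linearly independent on $S_k$.
\item[(ii)] If $X\geq Bk^d$, then $V_X=0$.
\item[(iii)] For every $X>0$, the space $V_X$ is contained in the span of the integral forms $g\in S_k$ with $\|g\|\leq(C_4k^d/X)^{k/2}$.
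\end{itemize}
\end{prop}

\begin{proof}
(i) Take $a=(3C_0)^{-d}$. If $k<C_0$ there is nothing to prove. Otherwise let $j=\lfloor k/C_0\rfloor$, so that $j^d>ak^d$. By Lemmas \ref{lem:jets} and \ref{lem:fil}, the space $S_k$ maps onto $\bigoplus_x\fm_x/\Fil^jR_x$. The $a_\iota$ with $\Nm(\iota)<j^d$ are coordinates on this quotient.

(ii) This is Siegel's classical argument. Let $0\neq g\in V_X$. The function $|g|$ attains its maximum $m$ at some point $z=u+iy$ of some $\fS_x$. Computing the Fourier coefficients at height $y/2$, we find
\[
(n_x\Nm y)^{k/2}|a_x(\xi,g)|\leq2^{dk/2}\,m\,e^{\pi\tr\xi y}.
\]
Insert this in the expansion at $z$, and use $y_i\geq1/b$ and $\tr\xi\gg|\xi|$. For some constant $\kappa$ we get
\[
1\leq2^{dk/2}\sum_{|\xi|^d>X}e^{-\pi\tr\xi/b}\ll2^{dk/2}\exp(-\kappa X^{1/d}).
\]
Hence $X\ll k^d$.

(iii) We may assume $B\geq1$ and, by (ii), $X<Bk^d$. Put $C=\max\{C_0,C_1\}$ and $j=\lfloor(X/B)^{1/d}/C\rfloor$. Then $C_0j\leq k$ and $(C_1j)^d\leq X$. If $j\geq1$ and $g\in V_X$, then $g_x\in\fm_x^j$ for all $x$ by Lemma \ref{lem:fil}, so $g\in(S^j)_k$ by Lemma \ref{lem:jets}. Thus in all cases $V_X\subset(S^{j'})_k$, where
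\[
j'=\max\{j,1\}\geq(X/B)^{1/d}/2C.
\]
Now apply Lemma \ref{lem:small}.
\end{proof}

\section{Congruence}

We now combine Proposition \ref{prop:key} with the fact that a non-zero ideal has norm at least one.

\begin{thm}\label{thm:main}
Let $F$ be a totally real field and $\fn$ a non-zero ideal of its ring of integers. There is a constant $A$ with the following property. For every even $k\geq2$, every number field $K\subset\bfC$ and every non-zero $t\in\bfT_k\otimes K$, the linear form $\beta_t$ is a $\bfC$-linear combination of the $a_\iota$ with
\[
\Nm(\iota)\leq A\,H(t)^{2/k}.
\]
If $\fn=\mO$, then $t$ is a $\bfC$-linear combination of the $T(\fa)$ with $\Nm\fa\leq A\,H(t)^{2/k}$.
\end{thm}

\begin{proof}
Put $A=C_3^dC_4$ and let $X>A\,H(t)^{2/k}$. Let $g\in S_k$ be integral with $\|g\|\leq(C_4k^d/X)^{k/2}$, and put $\beta=\beta_t(g)\in K$. Since $\bfT_k$ preserves integral forms, we have $\beta\,\eta(t)\subset\mO_K$. For each embedding $\sigma$ of $K$ we have $\sigma\beta=c(\mO,(\sigma t)g)$. So Lemma \ref{lem:first} gives
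\[
|\sigma\beta|\leq(C_3/k)^{dk/2}\,\|\sigma t\|\,\|g\|\leq\|\sigma t\|\,(A/X)^{k/2}.
\]
Taking the product over $\sigma$, we obtain
\[
|\Nm_{K/\bfQ}\beta|\cdot\Nm\eta(t)\leq\big(H(t)(A/X)^{k/2}\big)^{[K:\bfQ]}<1 .
\]
If $\beta$ were non-zero, the left side would be the norm of a non-zero integral ideal. Hence $\beta=0$.

By Proposition \ref{prop:key}(iii), the linear form $\beta_t$ vanishes on $V_X$. It is therefore a linear combination of the $a_\iota$ with $\Nm(\iota)\leq X$. The numbers $\Nm(\iota)$ form a discrete set, so the first assertion follows on taking $X$ close to $A\,H(t)^{2/k}$. If $\fn=\mO$, the $a_\iota$ are the linear forms $\beta_{T(\fa)}$. The second assertion follows because $\beta_t$ determines $t$.
\end{proof}

\begin{thm}\label{thm:newform}
Let $F$ be a totally real field of degree $d$ and $\fn$ a non-zero ideal of its ring of integers. There is a constant $c>0$ such that every newform $f$ of level $\fn$, trivial central character and even parallel weight $k$ satisfies
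\[
\#(\mO_{K_f}/\eta_f)\geq(ck^d)^{k[K_f:\bfQ]/2}.
\]
\end{thm}

\begin{proof}
Put $X=A\,H(e_f)^{2/k}$. By Theorem \ref{thm:main} we can write
\[
\beta_{e_f}=\sum_{\Nm(\iota)\leq X}b_\iota a_\iota .
\]
Since $\beta_{e_f}(f)=1$, not all $b_\iota$ vanish. Choose $\iota_0=(x,\xi)$ with $b_{\iota_0}\neq0$ and $\Nm(\iota_0)$ maximal.

Let $\fp=(\varpi)$ be as in Lemma \ref{lem:hecke}. We have
\[
\beta_{e_f}\circ\big(T(\fp)-c(\fp,f)\big)=0\quad\text{on }S_k.
\]
By Lemma \ref{lem:hecke} this is a linear relation among the $a_\iota$ with $\Nm(\iota)\leq X\Nm\fp$. Multiplication by $\varpi$ is injective on $L_x^+/U_x$, and $\Nm(\iota_0)$ is maximal. So the orbit of $\varpi\xi$ at the cusp $x$ occurs in exactly one term of the relation, with coefficient $b_{\iota_0}$ times a root of unity. The relation is therefore non-trivial, and Proposition \ref{prop:key}(i) gives $X\Nm\fp>ak^d$. This is the assertion, with $c=a/(A\Nm\fp)$.
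\end{proof}

\begin{rem}
Let $I_f=\ker\lambda_f$. The Fitting ideal of $I_f/I_f^2$ over $\mO_{K_f}$ is contained in $\eta_f$ \cite[Appendix]{Wiles}. So the bound of Theorem \ref{thm:newform} also holds for the order of the cotangent module $I_f/I_f^2$.
\end{rem}

\section{Arithmetic properties of the Hecke algebra}

For the rest of the paper we assume $\fn=\mO$, and we write $D=\dim S_k$. By Proposition \ref{prop:key} we have $D\ll k^d$, and $D\gg k^d$ for large $k$.

\subsection{Connectedness}
Let $\mH$ be the polynomial ring over $\bfC$ in variables $X_\fp$ indexed by the primes of $\mO$. It acts on $S_k$ by $X_\fp\mapsto T(\fp)$. For $\fa=\prod\fp^{n_\fp}$ put $X_\fa=\prod X_\fp^{n_\fp}$. For $0\neq P\in\mH$ let $\langle P\rangle$ be the largest value of $\Nm\fa$ such that $X_\fa$ occurs in $P$. Its logarithm is a weighted degree, so
\[
\langle PQ\rangle=\langle P\rangle\langle Q\rangle .
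\]
By the Hecke relations, $X_\fa$ acts as $T(\fa)$ plus a linear combination of the $T(\fb)$ with $\Nm\fb<\Nm\fa$. Proposition \ref{prop:key}(i) therefore says that
\begin{equation}\label{eq:faithful}
\text{if $0\neq P\in\mH$ acts as zero on $S_k$, then $\langle P\rangle>ak^d$.}
\end{equation}

\begin{thm}\label{thm:sets}
Let $F$ be a totally real field of degree $d$. There is a constant $c>0$ with the following property. Let $\Sigma$ be a set of $s$ normalized eigenforms of level one, trivial central character and even parallel weight $k$, where $0<s<D$. Let $K$ be a number field with $e_\Sigma\in\bfT_k\otimes K$. Then
\[
\#(\mO_K/\eta_\Sigma)\geq\left(\frac{ck^d}{\min\{s,k^{d/2}\}}\right)^{k[K:\bfQ]/2}.
\]
\end{thm}

\begin{proof}
By Theorem \ref{thm:main} there is $P\in\mH$ which acts as $e_\Sigma$ and satisfies
\[
\langle P\rangle\leq A\,H(e_\Sigma)^{2/k}.
\]
Since $0<s<D$, the polynomial $P$ is not constant. Hence $P(P-1)$ is non-zero. It acts as zero, so \eqref{eq:faithful} gives $\langle P\rangle^2>ak^d$.

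There is a constant $C$ such that more than $s$ ideals have norm at most $Cs$. So there is a non-zero $Q\in\mH$ with $\langle Q\rangle\leq Cs$ which annihilates the $s$ eigenforms in $\Sigma$. Then $PQ$ is non-zero and acts as zero, so $Cs\langle P\rangle>ak^d$. The two lower bounds for $\langle P\rangle$ give the theorem.
\end{proof}

Let $K$ be a number field containing the coefficients of all normalized eigenforms in $S_k$. Two of them, $f$ and $f'$, are \emph{congruent} modulo a prime $\fl$ of $K$ if $c(\fa,f)\equiv c(\fa,f')\pmod{\fl}$ for all $\fa$.

\begin{cor}\label{cor:connected}
For all sufficiently large even $k$ the spectrum of $\bfT_k$ is connected. Moreover, any two normalized eigenforms in $S_k$ are the ends of a chain of normalized eigenforms in $S_k$ in which consecutive terms are congruent modulo some prime of $K$.
\end{cor}

\begin{proof}
Suppose $ck^{d/2}>1$, with $c$ as in Theorem \ref{thm:sets}. Then $\eta_\Sigma\neq\mO_K$ whenever $0<\#\Sigma<D$. An idempotent of $\bfT_k$ is of the form $e_\Sigma$ with $\eta_\Sigma=\mO_K$, so it is $0$ or $1$.

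Now let $\Sigma$ be the set of eigenforms joined to a given one by a chain. For each prime $\fl$ let $\mO_{K,\fl}$ be the completion. The ring $\bfT_k\otimes\mO_{K,\fl}$ is a product of local rings, one for each congruence class of eigenforms modulo $\fl$. As $\Sigma$ is a union of such classes, $e_\Sigma$ lies in this ring. Hence $\eta_\Sigma=\mO_K$, and $\Sigma$ contains all the eigenforms.
\end{proof}

\subsection{Successive minima and the discriminant}
The eigenvalues identify $\bfT_k\otimes\bfR$ with $\bfR^D$, and the operator norm with the maximum norm. The lattice $\bfT_k$ has covolume $(\disc\bfT_k)^{1/2}$, where $\disc$ denotes the discriminant of the trace form. Let $\mu_i$ be the least number such that $\bfT_k$ contains $i$ linearly independent elements of norm at most $\mu_i$.

\begin{thm}\label{thm:minima}
There are constants $c$ and $C$ such that for all even $k$ with $D\geq1$,
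\[
(ci)^{k/2}\leq\mu_i\leq(Ci)^{k/2}\qquad(1\leq i\leq D).
\]
Consequently
\[
\log\disc\bfT_k=kD\log D+O(kD).
\]
\end{thm}

\begin{proof}
For $t\in\bfT_k$ we have $H(t)=\|t\|$. By Theorem \ref{thm:main}, the elements of norm at most $\mu_i$ lie in the span of the $T(\fa)$ with $\Nm\fa\leq A\mu_i^{2/k}$. Counting ideals gives $i\ll\mu_i^{2/k}$, which is the lower bound.

For the upper bound, choose a constant $C'$ such that for every $i$ at least $i$ ideals have norm at most $C'i$. If $C'i\leq ak^d$, the corresponding operators $T(\fa)$ are linearly independent by Proposition \ref{prop:key}(i). If $C'i>ak^d$, we use the $T(\fa)$ with $\Nm\fa\leq Bk^d$, which span $\bfT_k\otimes\bfC$ by Proposition \ref{prop:key}(ii). In either case there are $i$ independent operators $T(\fa)$ with $\Nm\fa\ll i$. The operator $T(\fa)$ is $\Nm\fa^{k/2-1}$ times a sum of $\sum_{\fb\mid\fa}\Nm\fb\leq\Nm\fa^2$ translations, each of which is unitary. So $\|T(\fa)\|\leq\Nm\fa^{k/2+1}$. Since $i\ll k^d$, the extra factor $\Nm\fa$ is $e^{O(k)}$, and the upper bound follows.

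Finally, Minkowski's second theorem gives
\[
\mu_1\cdots\mu_D\leq(\disc\bfT_k)^{1/2}\leq D!\,\mu_1\cdots\mu_D .
\]
We take logarithms and use $\log D!=D\log D+O(D)$ and $\log D=O(k)$.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $K$ contain all the coefficient fields. Put $R=\bfT_k\otimes\mO_K$, and let $\widetilde R=\mO_K^D$ be its normalization. The conductor of $R$ is $\mathfrak{c}=\bigoplus_f\eta_f\mO_K$. The classical inequality $\#(\widetilde R/\mathfrak{c})\leq\#(\widetilde R/R)^2$ for reduced one-dimensional rings \cite{HK} becomes
\begin{equation}\label{eq:conductor}
\prod_fH(e_f)\leq\disc\bfT_k .
\end{equation}
By Theorem \ref{thm:minima}, the mean value of $\log H(e_f)$ is at most $dk\log k+O(k)$. By Theorem \ref{thm:newform}, each individual value is at least $\frac12dk\log k-O(k)$. So $k\log k$ is the correct order of magnitude, and the constant $d/2$ can at best be doubled.
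\end{rem}

\section{Examples}

Let $F/\bfQ$ be cyclic of degree $d\geq2$, and let $\Sigma$ be the set of base changes \cite{Langlands} to $F$ of the normalized eigenforms of weight $k$ for $\SL_2(\bfZ)$. Congruences between base changes and other Hilbert eigenforms are the subject of the conjectures of Doi, Hida and Ishii \cite{DHI}. The set $\Sigma$ is stable under Galois conjugation and has at most $k/12$ elements, so $e_\Sigma\in\bfT_k\otimes\bfQ$ and $0<\#\Sigma<D$ for large $k$. Write $\eta_\Sigma=m\bfZ$ with $m>0$. Theorem \ref{thm:sets} gives
\[
m\geq(ck^{d-1})^{k/2}.
\]
This can be read as a congruence between Fourier expansions. The pairing $(t,g)\mapsto\beta_t(g)$ makes $\bfT_k$ the dual of the lattice of integral cusp forms. So there is an integral $g_0\in S_k$ with $c(\mO,e_\Sigma g_0)=1/m$. Put
\[
g=me_\Sigma g_0,\qquad g'=g-mg_0 .
\]
Both forms are integral. The form $g$ is a linear combination of base changes with $c(\mO,g)=1$, the form $g'$ is orthogonal to every member of $\Sigma$, and $g\equiv g'\pmod m$.

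Now take $F=\bfQ$, so that $D=k/12+O(1)$. Theorems \ref{thm:newform} and \ref{thm:minima} say that every normalized cuspidal eigenform $f$ for $\SL_2(\bfZ)$ satisfies
\[
\frac{\log\#(\mO_{K_f}/\eta_f)}{[K_f:\bfQ]}\geq\frac k2\log k-O(k),
\]
and that
\[
\log\disc\bfT_k=\frac{k^2}{12}\log k+O(k^2).
\]
The first weight with $D>1$ is $k=24$. Here $\bfT_{24}=\bfZ[T(2)]$, and $T(2)$ has eigenvalues $540\pm12\sqrt{144169}$. For either eigenform $\eta_f=(24\sqrt{144169})$, so
\[
\#(\mO_{K_f}/\eta_f)=2^6\cdot3^2\cdot144169=\disc\bfT_{24},
\]
and equality holds in \eqref{eq:conductor}. The projection $e_f$ is a linear combination of $T(1)$ and $T(2)$, and the quantity appearing in Theorem \ref{thm:main} is $H(e_f)^{2/24}\approx2.14$.

\end{document}
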